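\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\renewcommand{\thealgorithm}{\Alph{algorithm}}

\newcommand{\enorm}[1]{|\mkern-1.5mu|\mkern-1.5mu|#1|\mkern-1.5mu|\mkern-1.5mu|}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\BB}{\mathcal B}
\newcommand{\KK}{\mathcal K}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathrm H}
\newcommand{\bA}{\boldsymbol A}
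\newcommand{\bb}{\boldsymbol b}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\one}{\mathbf 1}
\newcommand{\kk}{{\underline k}}
\newcommand{\jj}{{\underline j}}
\newcommand{\elll}{{\underline\ell}}
\newcommand{\Cstab}{C_{\rm stab}}
\newcommand{\qalg}{q_{\rm alg}}
\newcommand{\qsym}{q_{\rm sym}^\star}
\newcommand{\lsym}{\lambda_{\rm sym}}
\newcommand{\lalg}{\lambda_{\rm alg}}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title[On instance optimality of AFEM with inexact solver]{On instance optimality of adaptive FEM with D\"orfler marking and inexact solver}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{adaptive finite element method, instance optimality, D\"orfler marking, inexact solver, optimal complexity}
\subjclass[2020]{41A25, 65N15, 65N30, 65N50, 65Y20}

\begin{document}

\begin{abstract}
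An adaptive finite element method (AFEM) should use at most a fixed multiple of the number of elements of the best mesh with the same accuracy. For the standard AFEM with D\"orfler marking, the available theory guarantees this only at the level of algebraic convergence rates and, for iterative solvers, only for small adaptivity parameters. This work proves the property itself, known as instance optimality, for the unmodified algorithm. The result holds for every marking parameter $0<\theta<1$ and every solver-stopping parameter $\lambda<\lambda^\star\sqrt{1-\theta}$, where $\lambda^\star$ is explicit. It covers general second-order linear elliptic PDEs in any dimension and with any polynomial degree, nested solvers, and strongly monotone PDEs with lowest-order elements. Optimal complexity follows in the same range. Counterexamples show that, for general contractive solvers, this range is sharp up to the value of $\lambda^\star$.
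\end{abstract}

\maketitle

\section{Introduction}

The optimality theory of adaptive finite element methods (AFEMs) has grown around the marking criterion of D\"orfler~\cite{Doe}. The loop
\begin{equation}\label{eq:loop}
\boxed{\mathtt{solve}}\ \longrightarrow\ \boxed{\mathtt{estimate}}\ \longrightarrow\ \boxed{\mathtt{mark}}\ \longrightarrow\ \boxed{\mathtt{refine}}
\end{equation}
selects meshes $\TT_\ell$ from the set $\T$ of all refinements of an initial mesh and computes Galerkin solutions $u_\ell^\star$ with error estimators $\eta_\ell^\star$. Its natural benchmark is the least number of elements needed for accuracy $t\ge0$,
\begin{equation}\label{eq:N}
N(t)\coloneqq\min\{\#\TT_H:\TT_H\in\T,\ \eta_H^\star\le t\},\qquad\min\emptyset\coloneqq\infty.
\end{equation}
The classical results~\cite{Ste07,CKNS,CFPP} assert \emph{optimal rates}: If $N(t)=\mathcal O(t^{-1/s})$, then $\#\TT_\ell=\mathcal O((\eta_\ell^\star)^{-1/s})$. They need a small marking parameter $\theta$, and the axioms of~\cite{CFPP} alone cannot give more~\cite{DK}. Recently, Diening and Storn~\cite{DS} obtained optimal rates for all $0<\theta<1$ for the Poisson problem with exact solver.

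Optimal rates compare the algorithm only with algebraic majorants of $N$. The stronger property of \emph{instance optimality} compares it with $N$ itself, i.e.,
\begin{equation}\label{eq:intro:inst}
\#\TT_\ell\le C\,N(\eta_\ell^\star)\quad\text{for all }\ell\in\N_0,
\end{equation}
where $C$ is independent of the right-hand side. Diening, Kreuzer, and Stevenson~\cite{DKS} proved this for a modified maximum strategy and the two-dimensional Poisson problem; see~\cite{KS,IP} for extensions in two dimensions, \cite{Li} for recent results on rates for maximum marking, and~\cite{FGN} for an instance-optimal space-time method that works in phases with an acceptance test. To the best of our knowledge, \eqref{eq:intro:inst} has not been known for~\eqref{eq:loop} with D\"orfler marking, even for the Poisson problem and small $\theta$.

In practice, $u_\ell^\star$ is replaced by the iterates $u_\ell^k$ of a contractive solver, which is stopped once its increment is at most $\lambda$ times the estimator. Building on~\cite{GHPS,Fei}, Bringmann, Feischl, Mira\c ci, Praetorius, and Streitberger~\cite{BFMPS} prove full R-linear convergence of a quasi-error $\HH_\ell^k$ for all $\theta$ and $\lambda$. They deduce \emph{optimal complexity}, i.e., optimal rates with respect to the cumulative cost, if both parameters are sufficiently small. Small parameters are also required for optimal complexity in the later works~\cite{MPS,BLP,FHMP}.

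In this paper, we improve both the conclusion and the parameter range of the optimality theorems in~\cite{BFMPS}, without changing the algorithms. With the contraction factor $\qalg$ of the solver and the stability constant $\Cstab$ of the estimator, the main result (Theorem~\ref{thm:single}) reads
\begin{equation}\label{eq:intro:main}
\theta+\Big(\frac{\Cstab\,\qalg}{1-\qalg}\,\lambda\Big)^2<1
\quad\Longrightarrow\quad
\#\TT_\ell\le C\,N(\HH_\ell^k)\quad\text{for all iterates }u_\ell^k.
\end{equation}
The key observation is that an optimal mesh can be compared with $\TT_\ell$ through their common \emph{coarsening} as well as their common refinement. This sharpens the usual bound $\#\MM_\ell\le C\,N(\kappa\eta_\ell^\star)$ for the marked elements to
\[
\#\MM_\ell\le C\,\big[N(\kappa\,\eta_\ell^\star)-N(\eta_\ell^\star/\kappa)\big]\quad\text{with a fixed }0<\kappa<1,
\]
and R-linear convergence makes these differences telescope. To reach all $\theta<1$, we extend the estimator concentration of~\cite{DS} to nonsymmetric problems with variable coefficients and, in a modified form, to nonlinear problems.

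It is natural to ask whether the restriction on $\lambda$ can be dropped. For general contractive solvers, it cannot: Optimal rates may fail whenever $\lambda^2\ge C(1-\theta)$ (Theorem~\ref{thm:counter}). Nevertheless, for arbitrary $\lambda$ and $\theta\le1/2$, every achievable rate $s<c_{\rm opt}/\theta$ is attained with optimal complexity (Theorem~\ref{thm:anylambda}). This bound is again sharp up to the constant.

The paper is organized as follows. Section~\ref{sec:setting} introduces the model problem and the required properties of the estimator. Section~\ref{sec:exact} develops the counting argument and proves~\eqref{eq:intro:inst}. Sections~\ref{sec:single} and~\ref{sec:double} treat contractive and nested solvers, and Section~\ref{sec:nonlinear} treats nonlinear PDEs. Section~\ref{sec:counter} contains the counterexamples. The multilevel estimates are proved in Appendix~\ref{app}.

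We write $A\lesssim B$ for $A\le CB$ and $A\simeq B$ for $A\lesssim B\lesssim A$. Unless stated otherwise, constants may depend on the initial mesh, the polynomial degree, the differential operator, the parameters of algorithm and solver, and the rate $s$ where it occurs. They never depend on the right-hand side, the initial guess, or the refined meshes. Constants $C_\varepsilon$ depend additionally on $\varepsilon$ and may change from line to line.

\section{General second-order linear elliptic PDEs}\label{sec:setting}

Let $\Omega\subset\R^d$, $d\ge1$, be a bounded polyhedral Lipschitz domain with a conforming simplicial triangulation $\TT_0$. The model problem reads
\begin{equation}\label{eq:pde}
-\Div(\bA\nabla u^\star)+\bb\cdot\nabla u^\star+cu^\star=f-\Div\bff\ \text{ in }\Omega,\qquad u^\star=0\ \text{ on }\partial\Omega.
\end{equation}
Here, $\bb,c\in L^\infty$ and $f\in L^2$, while the symmetric matrix $\bA$ and the vector $\bff$ belong to $W^{1,\infty}(T)$ for all $T\in\TT_0$. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and norm of $L^2(\Omega)$. We assume that $a(u,v)\coloneqq\langle\bA\nabla u,\nabla v\rangle$ and $b(u,v)\coloneqq a(u,v)+\langle\bb\cdot\nabla u+cu,v\rangle$ are elliptic on $H^1_0(\Omega)$, and we set $\enorm v\coloneqq a(v,v)^{1/2}$ and $F(v)\coloneqq\langle f,v\rangle+\langle\bff,\nabla v\rangle$.

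Meshes are refined by newest-vertex bisection, where $\TT_0$ is admissible in the sense of~\cite{Ste08} if $d\ge3$. Let $\F$ be the binary forest of all simplices obtained from $\TT_0$ by bisection, and let $\widehat\TT_j$ consist of all $\sigma\in\F$ of generation $\gen\sigma=j$. These simplices are uniformly shape regular with $\diam\sigma\simeq h_j\coloneqq2^{-j/d}$. Let $\T$ be the set of all conforming triangulations $\TT_H\subset\F$. For $d=1$, conformity shall mean that the generations of neighbors differ by at most one. We write $\T(\TT_H)$ for the refinements of $\TT_H$ in $\T$, and $\mathtt{refine}(\TT_H,\MM_H)$ for the coarsest one in which all elements of $\MM_H$ are bisected.

We use the following standard facts; see~\cite{BDD,Ste08,KPP,AFFKP}. The generations of touching elements of $\TT_H\in\T$ differ by at most some fixed $j_0\in\N$. There holds $\widehat\TT_j\in\T$ for $j\in d\N_0$ and $\#\mathtt{refine}(\TT_H,\MM_H)\lesssim\#\TT_H$. Every sequence $\TT_{\ell+1}=\mathtt{refine}(\TT_\ell,\MM_\ell)$ satisfies the closure estimate
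\begin{equation}\label{eq:closure}
\#\TT_{L+1}\le\#\TT_0+C_{\rm cls}\sum_{\ell=0}^L\#\MM_\ell\quad\text{for all }L\in\N_0.
\end{equation}

A mesh $\TT_H$ is determined by the set of the $\#\TT_H-\#\TT_0$ simplices that were bisected to create it. Union and intersection of two such sets define the overlay $\TT_H\vee\TT_h$ and the finest common coarsening $\TT_H\wedge\TT_h$. Therefore,
\begin{equation}\label{eq:lattice}
\#(\TT_H\vee\TT_h)+\#(\TT_H\wedge\TT_h)=\#\TT_H+\#\TT_h
\quad\text{and}\quad
\TT_H\wedge\TT_h\subseteq\TT_H\cup\TT_h.
\end{equation}
The overlay belongs to $\T$; see~\cite{CKNS}. So does $\TT_H\wedge\TT_h$. For $d=1$, this is clear. For $d\ge2$, we only need to consider two of its elements $T\in\TT_H\setminus\TT_h$ and $T'\in\TT_h\setminus\TT_H$. A common point lies in the relative interior of subsimplices $E$ of $T$ and $E'$ of $T'$. Since $T'$ is a union of elements of the conforming mesh $\TT_H$, we have $E\subseteq E'$, and symmetry gives $E=E'$.

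For fixed $p\in\N$, let $\XX_H\subset H^1_0(\Omega)$ be the space of continuous $\TT_H$-piecewise polynomials of degree at most $p$. The Galerkin solution $u_H^\star\in\XX_H$ solves $b(u_H^\star,v_H)=F(v_H)$ for all $v_H\in\XX_H$ and satisfies the C\'ea lemma $\enorm{u^\star-u_H^\star}\lesssim\min_{v_H\in\XX_H}\enorm{u^\star-v_H}$. The residual indicators are
\begin{align*}
\eta_H(T,v_H)^2\coloneqq{}&|T|^{2/d}\,\|{-}\Div(\bA\nabla v_H-\bff)+\bb\cdot\nabla v_H+cv_H-f\|_{L^2(T)}^2\\
&+|T|^{1/d}\,\|[\![(\bA\nabla v_H-\bff)\cdot\boldsymbol n]\!]\|_{L^2(\partial T\cap\Omega)}^2.
\end{align*}
We abbreviate $\eta_H(\UU,v_H)^2\coloneqq\sum_{T\in\UU}\eta_H(T,v_H)^2$, $\eta_H(v_H)\coloneqq\eta_H(\TT_H,v_H)$, and $\eta_H^\star\coloneqq\eta_H(u_H^\star)$. The following properties are taken from~\cite{CFPP,Fei}; see also~\cite[Section~2]{BFMPS}.

\begin{proposition}[axioms of adaptivity]\label{prop:axioms}
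There exist $\Cstab,C_{\rm rel},C_{\rm orth}>0$, $C_{\rm mon}\ge1$, $0<q_{\rm red}<1$, and $0<\delta\le1$ such that, for all $\TT_H\in\T$, $\TT_h\in\T(\TT_H)$, $\UU\subseteq\TT_H\cap\TT_h$, $v_H\in\XX_H$, and $v_h\in\XX_h$,
\begin{gather}
|\eta_h(\UU,v_h)-\eta_H(\UU,v_H)|\le\Cstab\enorm{v_h-v_H},\tag{A1}\label{A1}\\
\eta_h(\TT_h\setminus\TT_H,v_H)\le q_{\rm red}\,\eta_H(\TT_H\setminus\TT_h,v_H),\tag{A2}\label{A2}\\
\enorm{u^\star-u_H^\star}\le C_{\rm rel}\,\eta_H^\star,\tag{A3}\label{A3}\\
\eta_h^\star\le C_{\rm mon}\,\eta_H^\star.\tag{QM}\label{QM}
\end{gather}
Moreover, all successively finer meshes $\TT_{H_0},\dots,\TT_{H_n}\in\T$ satisfy
\begin{equation}
\sum_{i=0}^{n-1}\enorm{u_{H_{i+1}}^\star-u_{H_i}^\star}^2\le C_{\rm orth}\,n^{1-\delta}\,\enorm{u^\star-u_{H_0}^\star}^2.\tag{A4}\label{A4}
\end{equation}
\end{proposition}

Our analysis needs two further properties. The first is a relative of the lower diamond estimate of~\cite{DKS} that requires no energy functional.

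\begin{proposition}[stability under common coarsening]\label{prop:meet}
There exists $C_\wedge\ge1$ such that, for all $\TT_H,\TT_h\in\T$, the mesh $\TT_\wedge\coloneqq\TT_H\wedge\TT_h$ satisfies $\eta_\wedge^\star\le C_\wedge(\eta_H^\star+\eta_h^\star)$.
\end{proposition}

\begin{proof}
Veeser~\cite{Vee} proves that, on shape-regular conforming meshes of a Lipschitz domain,
\[
\min_{v_\wedge\in\XX_\wedge}\|\nabla(v-v_\wedge)\|^2\lesssim\sum_{T\in\TT_\wedge}\ \min_{\deg P\le p}\|\nabla(v-P)\|_{L^2(T)}^2\quad\text{for all }v\in H^1_0(\Omega).
\]
We take $v=u^\star$. By~\eqref{eq:lattice}, we may choose $P=u_H^\star|_T$ or $P=u_h^\star|_T$ on each $T\in\TT_\wedge$. The C\'ea lemma and~\eqref{A3} yield $\enorm{u^\star-u_\wedge^\star}\lesssim\eta_H^\star+\eta_h^\star$. Applying~\eqref{A1} on $\TT_\wedge\cap\TT_H$ and on $\TT_\wedge\cap\TT_h$, we conclude
\[
\eta_\wedge^\star\le\eta_H^\star+\eta_h^\star+\Cstab\big(\enorm{u_H^\star-u_\wedge^\star}+\enorm{u_h^\star-u_\wedge^\star}\big)\lesssim\eta_H^\star+\eta_h^\star.\qedhere
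\]
\end{proof}

\begin{proposition}[estimator concentration]\label{prop:conc}
For every $\varepsilon>0$, there exists $C_\varepsilon>0$ such that, for all $\TT_H\in\T$ and $\TT_h\in\T(\TT_H)$, there is a set $\UU\subseteq\TT_H$ with
\[
\#\UU\le C_\varepsilon(\#\TT_h-\#\TT_H)\quad\text{and}\quad\eta_H(\TT_H\setminus\UU,u_H^\star)\le\varepsilon\,\eta_H^\star+\eta_h^\star.
\]
\end{proposition}

\begin{remark}
Estimator concentration is due to~\cite{DS}, where it is derived for the Poisson problem from fractional Sobolev stability of the Ritz projection. As there, our proof in Appendix~\ref{app} represents $u_h^\star-u_H^\star$ through a function supported on few elements. It then works with the sets of sparse vector fields
\begin{equation}\label{eq:Sigma}
\Sigma_n\coloneqq\Big\{\sum_{i=1}^n\one_{\sigma_i}P_i:\sigma_i\in\F,\ P_i\in\mathcal P\Big\},
\end{equation}
where $\mathcal P$ denotes the $\R^d$-valued polynomials of degree at most $p-1$. This approach also applies to nonlinear problems.
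\end{remark}

\section{AFEM with exact solution}\label{sec:exact}

Fix $0<\theta\le1$ and $C_{\rm mark}\ge1$. We call $\MM_H\subseteq\TT_H$ a \emph{D\"orfler set for} $v_H\in\XX_H$ if
\begin{equation}\label{eq:doerfler}
\theta\,\eta_H(v_H)^2\le\eta_H(\MM_H,v_H)^2
\end{equation}
and $\#\MM_H$ is at most $C_{\rm mark}$ times the least cardinality of a set with this property.

\begin{algorithm}[AFEM with exact solver]\label{alg:exact}
For $\ell=0,1,2,\dots$, compute $u_\ell^\star$ and its indicators, choose a D\"orfler set $\MM_\ell$ for $u_\ell^\star$, and set $\TT_{\ell+1}\coloneqq\mathtt{refine}(\TT_\ell,\MM_\ell)$.
\end{algorithm}

\begin{theorem}[instance optimality of Algorithm~\ref{alg:exact}]\label{thm:exact}
Let $0<\theta<1$ and $C_{\rm mark}\ge1$ be arbitrary. Then, there exists $C_{\rm inst}>0$ such that $\#\TT_\ell\le C_{\rm inst}\,N(\eta_\ell^\star)$ for all $\ell\in\N_0$.
\end{theorem}

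\begin{remark}
In other words, every mesh in $\T$ with fewer than $\#\TT_\ell/C_{\rm inst}$ elements has a larger estimator than $\TT_\ell$. The estimator is equivalent to the sum of energy error and oscillation~\cite{CKNS,CFPP}. By~\eqref{eq:doubling} below, the theorem thus holds equally for this total error, which is the quantity used in~\cite{DKS}.
\end{remark}

We recall from~\cite[Section~3]{BFMPS} that Algorithm~\ref{alg:exact} satisfies
\begin{equation}\label{eq:lin}
\eta_{\ell+n}^\star\le C_1q^n\,\eta_\ell^\star
\end{equation}
for all $\ell,n\in\N_0$, where $C_1\ge1$ and $0<q<1$ depend only on $\theta$ and the constants in Proposition~\ref{prop:axioms}. In particular, this holds for $\theta=1$ and any starting mesh in $\T$. A fixed number of steps thus reduces the estimator by any prescribed factor, while it increases the number of elements by a bounded factor. Hence, the nonincreasing function $N$ is finite on $(0,\infty)$, and
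\begin{equation}\label{eq:doubling}
N(\varepsilon t)\le C_\varepsilon\,N(t)\quad\text{for all }t\ge0\text{ and }\varepsilon>0.
\end{equation}

The proof of Theorem~\ref{thm:exact} rests on two lemmas, which already allow for inexact solutions. The first refines the comparison argument of~\cite{Ste07,DS}.

\begin{lemma}[cardinality of D\"orfler sets]\label{lem:marked}
Let $\rho\ge0$ with $\theta+\rho^2<1$. There exists $0<\kappa<1$ with the following property. Let $\TT_H\in\T$, let $v_H\in\XX_H$ satisfy
\begin{equation}\label{eq:pert}
\Cstab\enorm{u_H^\star-v_H}\le\rho\,\eta_H(v_H),
\end{equation}
and let $\MM_H$ be a D\"orfler set for $v_H$. If $\eta_H^\star=0$, then $\MM_H=\emptyset$. Otherwise,
\begin{equation}\label{eq:marked}
\#\MM_H\lesssim N(\kappa\,\eta_H^\star)-N(\eta_H^\star/\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Stability~\eqref{A1} and~\eqref{eq:pert} show
\begin{equation}\label{eq:equiv}
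(1-\rho)\,\eta_H(v_H)\le\eta_H^\star\le(1+\rho)\,\eta_H(v_H).
\end{equation}
This settles the case $\eta_H^\star=0$. Otherwise, define $\varepsilon>0$ by $\rho+2\varepsilon(1+\rho)=(1-\theta)^{1/2}$ and choose $\kappa>0$ with $C_{\rm mon}\kappa\le\varepsilon$ and $2C_\wedge\kappa\le1$. Take $\TT_{\rm opt}\in\T$ with $\eta_{\rm opt}^\star\le\kappa\eta_H^\star$ and $\#\TT_{\rm opt}=N(\kappa\eta_H^\star)$. By~\eqref{QM}, the overlay $\TT_h\coloneqq\TT_H\vee\TT_{\rm opt}$ satisfies $\eta_h^\star\le\varepsilon\eta_H^\star$. For the set $\UU$ from Proposition~\ref{prop:conc}, it follows that
\[
\eta_H(\TT_H\setminus\UU,v_H)\le2\varepsilon\,\eta_H^\star+\rho\,\eta_H(v_H)\le(1-\theta)^{1/2}\,\eta_H(v_H).
\]
Hence, $\UU$ satisfies~\eqref{eq:doerfler}, so that
\[
\#\MM_H\le C_{\rm mark}\,\#\UU\lesssim\#\TT_h-\#\TT_H\overset{\eqref{eq:lattice}}{=}\#\TT_{\rm opt}-\#(\TT_H\wedge\TT_{\rm opt}).
\]
By Proposition~\ref{prop:meet}, the estimator on $\TT_H\wedge\TT_{\rm opt}$ is at most $2C_\wedge\eta_H^\star\le\eta_H^\star/\kappa$. Therefore, this mesh has at least $N(\eta_H^\star/\kappa)$ elements.
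\end{proof}

\begin{lemma}[instance optimality criterion]\label{lem:criterion}
Let $\theta+\rho^2<1$ and $\elll\in\N_0\cup\{\infty\}$. For $0\le\ell<\elll$, let $\TT_{\ell+1}=\mathtt{refine}(\TT_\ell,\MM_\ell)$, where $\MM_\ell$ is a D\"orfler set for some $v_\ell\in\XX_\ell$ with~\eqref{eq:pert}. Suppose that~\eqref{eq:lin} holds for $\ell+n<\elll$ with some $C_1\ge1$ and $0<q<1$. Then, for every $C_2\ge1$,
\[
\#\TT_{L+1}\lesssim N(C_2\,\eta_L^\star)\quad\text{for all }0\le L<\elll,
\]
where the hidden constant also depends on $\rho$, $C_1$, $q$, and $C_2$.
\end{lemma}

\begin{proof}
Once the estimator vanishes, no more elements are marked. Since $N$ is nonincreasing and $N\ge\#\TT_0$, we may thus assume that $\eta_0^\star,\dots,\eta_L^\star>0$. Choose $m\in\N$ with $C_1q^m\le\kappa^2$. For $\ell+m\le L$, we have $\eta_{\ell+m}^\star/\kappa\le\kappa\eta_\ell^\star$ and hence $N(\kappa\eta_\ell^\star)\le N(\eta_{\ell+m}^\star/\kappa)$. When we sum~\eqref{eq:marked}, all but the last $m$ positive terms are therefore absorbed by negative ones. With $\eta_\ell^\star\ge\eta_L^\star/C_1$, this gives
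\[
\sum_{\ell=0}^L\#\MM_\ell\lesssim\sum_{\ell=0}^L\big[N(\kappa\eta_\ell^\star)-N(\eta_\ell^\star/\kappa)\big]\le m\,N(\kappa\eta_L^\star/C_1)\overset{\eqref{eq:doubling}}{\lesssim}N(C_2\,\eta_L^\star).
\]
The closure estimate~\eqref{eq:closure} concludes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:exact}}]
The case $\ell=0$ is trivial. For $\ell=L+1$, apply Lemma~\ref{lem:criterion} with $\rho=0$ and $C_2=C_{\rm mon}$, and note that $N(C_{\rm mon}\eta_L^\star)\le N(\eta_{L+1}^\star)$ by~\eqref{QM}.
\end{proof}

\section{AFEM with contractive solver}\label{sec:single}

Suppose that the maps $\Psi_H\colon\XX_H\to\XX_H$ satisfy, for some $0<\qalg<1$,
\begin{equation}\label{eq:contr}
\enorm{u_H^\star-\Psi_H(v_H)}\le\qalg\enorm{u_H^\star-v_H}\quad\text{for all }\TT_H\in\T\text{ and }v_H\in\XX_H.
\end{equation}
We consider the algorithm of~\cite{GHPS,BFMPS}.

\begin{algorithm}[AFEM with contractive solver]\label{alg:single}
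Given $\lambda>0$ and $u_0^0\in\XX_0$, do the following for $\ell=0,1,2,\dots$:
\begin{enumerate}[label=(\roman*)]
\item \textbf{Solve \& estimate:} Compute $u_\ell^k\coloneqq\Psi_\ell(u_\ell^{k-1})$ and its indicators for $k=1,2,\dots$, up to the first index $k=\kk=\kk[\ell]$ with
\begin{equation}\label{eq:stop}
\enorm{u_\ell^k-u_\ell^{k-1}}\le\lambda\,\eta_\ell(u_\ell^k).
\end{equation}
\item \textbf{Mark:} Choose a D\"orfler set $\MM_\ell$ for $u_\ell^\kk$.
\item \textbf{Refine:} Set $\TT_{\ell+1}\coloneqq\mathtt{refine}(\TT_\ell,\MM_\ell)$ and $u_{\ell+1}^0\coloneqq u_\ell^\kk$.
\end{enumerate}
\end{algorithm}

Let $\QQ$ be the set of all $(\ell,k)$ for which $u_\ell^k$ is defined, and let $|\ell,k|$ be the position of $(\ell,k)$ in the lexicographic order of $\QQ$. With $\elll\coloneqq\sup\{\ell:(\ell,0)\in\QQ\}$, the solver terminates precisely on the levels $\ell<\elll$. Quasi-error and cumulative cost are
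\[
\HH_\ell^k\coloneqq\enorm{u_\ell^\star-u_\ell^k}+\eta_\ell(u_\ell^k)\quad\text{and}\quad\mathtt{cost}(\ell,k)\coloneqq\sum_{|\ell',k'|\le|\ell,k|}\#\TT_{\ell'}.
\]
Note that $\enorm{u^\star-u_\ell^k}\lesssim\HH_\ell^k$ by~\eqref{A1} and~\eqref{A3}. For all $0<\theta\le1$ and $\lambda>0$, full R-linear convergence~\cite[Section~4]{BFMPS} provides $C_{\rm lin}>0$ and $0<q_{\rm lin}<1$ with
\begin{equation}\label{eq:full}
\HH_\ell^k\le C_{\rm lin}\,q_{\rm lin}^{|\ell,k|-|\ell',k'|}\,\HH_{\ell'}^{k'}\quad\text{whenever }|\ell',k'|\le|\ell,k|.
\end{equation}
These constants depend only on $\theta$, $\lambda$, $\qalg$, and the constants in Proposition~\ref{prop:axioms}. The following theorem is our main result.

\begin{theorem}[instance optimality of Algorithm~\ref{alg:single}]\label{thm:single}
Let $C_{\rm mark}\ge1$, and let $\theta,\lambda>0$ satisfy
\begin{equation}\label{eq:range}
\theta+(\lambda/\lambda^\star)^2<1,\quad\text{where}\quad\lambda^\star\coloneqq\frac{1-\qalg}{\qalg\,\Cstab}.
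\end{equation}
Then, there exists $C_{\rm inst}>0$, independent of $f$, $\bff$, and $u_0^0$, such that
\begin{equation}\label{eq:inst}
\#\TT_\ell\le C_{\rm inst}\,N(\HH_\ell^k)\quad\text{for all }(\ell,k)\in\QQ.
\end{equation}
\end{theorem}

\begin{remark}
With $r\coloneqq\lambda/\min\{1,\lambda^\star\}$ and the constant $C_{\rm drel}$ of discrete reliability, the optimality theorem in~\cite[Section~4]{BFMPS} assumes $r<1$ and
\[
(\theta^{1/2}+r)^2/(1-r)^2<(1+\Cstab^2C_{\rm drel}^2)^{-1}.
\]
This is strictly stronger than~\eqref{eq:range}. Its upper bound is~\eqref{eq:opt} below, which is a consequence of~\eqref{eq:inst}.
\end{remark}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:single}}]
For $\ell<\elll$, contraction~\eqref{eq:contr} and the stopping criterion~\eqref{eq:stop} give
\[
\enorm{u_\ell^\star-u_\ell^\kk}\le\frac{\qalg}{1-\qalg}\,\enorm{u_\ell^\kk-u_\ell^{\kk-1}}\le\frac{\qalg}{1-\qalg}\,\lambda\,\eta_\ell(u_\ell^\kk).
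\]
Thus, $v_\ell=u_\ell^\kk$ satisfies~\eqref{eq:pert} with $\rho=\lambda/\lambda^\star$, and~\eqref{eq:equiv} shows $\HH_\ell^\kk\simeq\eta_\ell^\star$. Consequently, \eqref{eq:full} implies~\eqref{eq:lin} for $\ell+n<\elll$, as well as $\HH_{L+1}^k\le C_2\,\eta_L^\star$ for all $(L+1,k)\in\QQ$ and some $C_2\ge1$. Lemma~\ref{lem:criterion} proves~\eqref{eq:inst} for $\ell\ge1$. The case $\ell=0$ is trivial.
\end{proof}

As usual, achievable rates $s>0$ are those for which
\[
\|u^\star\|_{\mathbb A_s}\coloneqq\sup_{n\in\N_0}\,(n+1)^s\min\{\eta_H^\star:\TT_H\in\T,\ \#\TT_H-\#\TT_0\le n\}<\infty.
\]

\begin{corollary}[optimal complexity]\label{cor:complexity}
Under~\eqref{eq:range}, it holds for all $s>0$ that
\begin{equation}\label{eq:opt}
\sup_{(\ell,k)\in\QQ}\mathtt{cost}(\ell,k)^s\,\HH_\ell^k\lesssim R_s\coloneqq\max\{\|u^\star\|_{\mathbb A_s},\HH_0^0\}.
\end{equation}
Moreover, $\mathtt{cost}(\ell,k)\lesssim\log(2+\HH_0^0/\HH_\ell^k)\,N(\HH_\ell^k)$ whenever $\HH_\ell^k>0$.
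\end{corollary}

\begin{proof}
By definition, $N(t)\le\#\TT_0+(\|u^\star\|_{\mathbb A_s}/t)^{1/s}$ and hence
\begin{equation}\label{eq:Nrate}
N(t)\lesssim(R_s/t)^{1/s}\quad\text{for }0<t\lesssim\HH_0^0.
\end{equation}
With~\eqref{eq:inst}, this yields $(\#\TT_\ell)^s\,\HH_\ell^k\lesssim R_s$ on $\QQ$. If $\HH_\ell^k>0$, then~\eqref{eq:full} and the geometric series show
\begin{equation}\label{eq:geom}
\mathtt{cost}(\ell,k)\lesssim\sum_{|\ell',k'|\le|\ell,k|}(R_s/\HH_{\ell'}^{k'})^{1/s}\lesssim(R_s/\HH_\ell^k)^{1/s}.
\end{equation}
The last claim follows from $\mathtt{cost}(\ell,k)\le|\ell,k|\,\#\TT_\ell$, since~\eqref{eq:full} bounds $|\ell,k|$ by a multiple of the logarithm.
\end{proof}

If $\lambda$ is large, the algebraic error may dominate the marking. The next theorem shows that a small marking parameter compensates for this.

\begin{theorem}[optimal complexity for arbitrary stopping parameter]\label{thm:anylambda}
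There exists $c_{\rm opt}>0$, depending only on $\qalg$, $C_{\rm mark}$, $C_{\rm cls}$, and the constants in Proposition~\ref{prop:axioms}, such that Algorithm~\ref{alg:single} satisfies~\eqref{eq:opt} for all $\lambda>0$, $0<\theta\le1/2$, and $0<s<c_{\rm opt}/\theta$.
\end{theorem}

\begin{proof}
For $\ell<\elll$, set $e_\ell\coloneqq\enorm{u_\ell^\star-u_\ell^\kk}$, $a_\ell\coloneqq e_\ell+\eta_\ell^\star\simeq\HH_\ell^\kk$, and $b_\ell\coloneqq\enorm{u_{\ell+1}^\star-u_\ell^\star}$. Call $\ell$ \emph{critical} if $2\Cstab e_\ell>\eta_\ell(u_\ell^\kk)$. In this case, $a_\ell\le(1+3\Cstab)e_\ell$. For $j\le L<\elll$, let $n(j,L)$ be the number of critical levels in $(j,L]$. The proof has two steps.

\textbf{Step~1 (number of critical levels).} All constants in this step are independent of $\theta$ and $\lambda$. Nested iteration gives $e_{\ell+1}\le\qalg(e_\ell+b_\ell)$ and hence
\begin{equation}\label{eq:conv}
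e_\ell\le\qalg^{\ell-j}e_j+\sum_{i=1}^{\ell-j}\qalg^i\,b_{\ell-i}\quad\text{for }j\le\ell<\elll.
\end{equation}
Since $b_{\ell-i}\lesssim\eta_j^\star$ by~\eqref{A3} and~\eqref{QM}, we infer $a_\ell\lesssim a_j$. Let $I$ be the set of critical levels in $(j,L]$, and suppose $n\coloneqq\#I\ge1$. For fixed $i$, apply~\eqref{A4} to $\TT_j$ and the at most $2n$ meshes $\TT_{\ell-i}$, $\TT_{\ell-i+1}$ with $\ell\in I$ and $\ell-i\ge j$. With~\eqref{A3}, the sum of the corresponding $b_{\ell-i}^2$ is bounded by $Cn^{1-\delta}a_j^2$. The triangle inequality in~\eqref{eq:conv} thus yields
\[
n^{1/2}a_L\lesssim\Big(\sum_{\ell\in I}e_\ell^2\Big)^{1/2}\lesssim n^{(1-\delta)/2}a_j.
\]
Hence, there exists $n_0\in\N$ such that $n(j,L)\ge n_0$ implies $a_L\le a_j/2$. Iteration gives
\begin{equation}\label{eq:critical}
a_L\lesssim2^{-n(j,L)/n_0}a_j\quad\text{for all }j\le L<\elll.
\end{equation}

\textbf{Step~2 (growth of the meshes).} Set $C_3\coloneqq C_{\rm cls}C_{\rm mark}$ and $c_{\rm opt}\coloneqq\log2/(C_3n_0)$. Let $a_L>0$ and $\ell\le L$. If $\ell$ is not critical, Lemma~\ref{lem:marked} applies with $\rho=1/2$. Then, $a_\ell\simeq\eta_\ell^\star$ and $\#\MM_\ell\lesssim N(a_\ell)$ by~\eqref{eq:doubling}. If $\ell$ is critical, we use $\#\MM_\ell\le C_{\rm mark}(\theta\,\#\TT_\ell+1)$, which holds because the $\lceil\theta\,\#\TT_\ell\rceil$ largest indicators satisfy~\eqref{eq:doerfler}. Therefore, $t_\ell\coloneqq\#\TT_0+C_{\rm cls}\sum_{j<\ell}\#\MM_j\ge\#\TT_\ell$ satisfies
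\[
t_{\ell+1}\le(1+C_3\theta\chi_\ell)\,t_\ell+C\,N(a_\ell),
\]
where $\chi_\ell=1$ on critical levels and $\chi_\ell=0$ otherwise. Induction, \eqref{eq:critical}, and~\eqref{eq:Nrate} show
\[
\#\TT_{L+1}\lesssim\sum_{j=0}^L\exp\big(C_3\theta\,n(j,L)\big)N(a_j)
\lesssim\Big(\frac{R_s}{a_L}\Big)^{1/s}\sum_{j=0}^L\Big(\frac{a_L}{a_j}\Big)^{1/s-\theta/c_{\rm opt}}.
\]
The last exponent is positive, so the sum is uniformly bounded by~\eqref{eq:full}. Since $\HH_{L+1}^k\lesssim a_L$ and $\HH_0^k\lesssim\HH_0^0$, we obtain $(\#\TT_\ell)^s\,\HH_\ell^k\lesssim R_s$ on all of $\QQ$ and conclude as in~\eqref{eq:geom}.
\end{proof}

\section{AFEM with nested contractive solvers}\label{sec:double}

For nonsymmetric problems, the works~\cite{BIM,BFMPS} use the Zarantonello map $\Phi_H\colon\XX_H\to\XX_H$,
\[
a(\Phi_H(w_H),v_H)=a(w_H,v_H)+\mu\,[F(v_H)-b(w_H,v_H)]\quad\text{for all }v_H\in\XX_H.
\]
We fix $\mu>0$ so small that $\Phi_H$ satisfies~\eqref{eq:contr} with a factor $\qsym<1$. The solution $w_H^\sharp=\Phi_H(w_H)$ of this symmetric system is approximated by an algebraic solver with $\enorm{w_H^\sharp-\Psi_H(w_H^\sharp;v_H)}\le\qalg\enorm{w_H^\sharp-v_H}$ for all $v_H\in\XX_H$.

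\begin{algorithm}[AFEM with nested contractive solvers]\label{alg:double}
Given $\lsym,\lalg>0$ and $u_0^{0,0}\in\XX_0$, do the following for $\ell=0,1,2,\dots$, where $u_\ell^{0,\jj}\coloneqq u_\ell^{0,\star}\coloneqq u_\ell^{0,0}$:
\begin{enumerate}[label=(\roman*)]
\item \textbf{Solve \& estimate:} For $k=1,2,\dots$, set $u_\ell^{k,0}\coloneqq u_\ell^{k-1,\jj}$ and let $u_\ell^{k,\star}\coloneqq\Phi_\ell(u_\ell^{k,0})$, which is not computed. Compute $u_\ell^{k,j}\coloneqq\Psi_\ell(u_\ell^{k,\star};u_\ell^{k,j-1})$ for $j=1,2,\dots$, up to the first index $j=\jj$ with
\[
\enorm{u_\ell^{k,j}-u_\ell^{k,j-1}}\le\lalg\big[\lsym\,\eta_\ell(u_\ell^{k,j})+\enorm{u_\ell^{k,j}-u_\ell^{k,0}}\big].
\]
Stop at the first index $k=\kk$ with $\enorm{u_\ell^{k,\jj}-u_\ell^{k,0}}\le\lsym\,\eta_\ell(u_\ell^{k,\jj})$.
\item \textbf{Mark:} Choose a D\"orfler set $\MM_\ell$ for $u_\ell^{\kk,\jj}$.
\item \textbf{Refine:} Set $\TT_{\ell+1}\coloneqq\mathtt{refine}(\TT_\ell,\MM_\ell)$ and $u_{\ell+1}^{0,0}\coloneqq u_\ell^{\kk,\jj}$.
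\end{enumerate}
\end{algorithm}

We extend $\QQ$, the step counter, and the cost to triples $(\ell,k,j)$, and define
\[
\HH_\ell^{k,j}\coloneqq\enorm{u_\ell^\star-u_\ell^{k,j}}+\enorm{u_\ell^{k,\star}-u_\ell^{k,j}}+\eta_\ell(u_\ell^{k,j}).
\]
Let $\gamma\coloneqq2\qalg\lalg/(1-\qalg)$ and $q_\theta\coloneqq[1-(1-q_{\rm red}^2)\theta]^{1/2}$. By~\cite[Section~5]{BFMPS}, this quasi-error satisfies the analogue of~\eqref{eq:full}, provided that
\begin{equation}\label{eq:double:lin}
\qsym+2\gamma<1\quad\text{and}\quad4\,\Cstab\,\gamma\,\lsym<(1-\qsym)(1-q_\theta).
\end{equation}
For given $\theta$ and $\lsym$, this holds for all sufficiently small $\lalg$.

\begin{theorem}[instance optimality of Algorithm~\ref{alg:double}]\label{thm:double}
Suppose~\eqref{eq:double:lin} and
\[
\theta+(\lsym/\lsym^\star)^2<1,\quad\text{where}\quad\lsym^\star\coloneqq\frac{1-\qsym}{(\qsym+\gamma)\,\Cstab}.
\]
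Then, $\#\TT_\ell\lesssim N(\HH_\ell^{k,j})$ for all $(\ell,k,j)\in\QQ$, and Corollary~\ref{cor:complexity} holds accordingly.
\end{theorem}

\begin{proof}
Let $v_\ell\coloneqq u_\ell^{\kk,\jj}$. Contraction of the algebraic solver and both stopping criteria give $\enorm{u_\ell^{\kk,\star}-v_\ell}\le\gamma\lsym\,\eta_\ell(v_\ell)$. Hence,
\[
\enorm{u_\ell^\star-v_\ell}\le\qsym\enorm{u_\ell^\star-u_\ell^{\kk,0}}+\gamma\lsym\,\eta_\ell(v_\ell)\le\qsym\enorm{u_\ell^\star-v_\ell}+(\qsym+\gamma)\lsym\,\eta_\ell(v_\ell).
\]
This proves~\eqref{eq:pert} with $\rho=\lsym/\lsym^\star$, and $\HH_\ell^{\kk,\jj}\simeq\eta_\ell^\star$. The proofs of Theorem~\ref{thm:single} and Corollary~\ref{cor:complexity} now apply without change.
\end{proof}

\section{Application to strongly monotone nonlinear PDEs}\label{sec:nonlinear}

As in~\cite[Section~6]{BFMPS}, let $p=1$ and consider
\begin{equation}\label{eq:nonlinear}
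-\Div\bA(\nabla u^\star)=f-\Div\bff\ \text{ in }\Omega,\qquad u^\star=0\ \text{ on }\partial\Omega,
\end{equation}
where $\bA(\xi)=\psi(|\xi|^2)\xi$ with $\psi\in C^1(\R_{\ge0})$ and $\psi(t^2)t-\psi(r^2)r\simeq t-r$ for all $t\ge r\ge0$. Then, $\bA\colon\R^d\to\R^d$ is Lipschitz continuous and strongly monotone. We set $a(u,v)\coloneqq\langle\nabla u,\nabla v\rangle$ and $b(u,v)\coloneqq\langle\bA(\nabla u),\nabla v\rangle$, and use the estimator with $\bA(\nabla v_H)$ and $\bb=0$, $c=0$. By~\cite[Section~6]{BFMPS}, the C\'ea lemma, Proposition~\ref{prop:axioms}, and all quoted results on R-linear convergence remain valid. Therefore, so do Proposition~\ref{prop:meet} and~\eqref{eq:doubling}.

\begin{theorem}[instance optimality for nonlinear PDEs]\label{thm:nonlinear}
Let $d\ge2$. Then, Theorems~\ref{thm:exact}, \ref{thm:single}, \ref{thm:anylambda}, and~\ref{thm:double} and Corollary~\ref{cor:complexity} hold for~\eqref{eq:nonlinear}.
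\end{theorem}

The additional difficulty is that the linearized coefficient depends on the solution. This leads to an extra term in the concentration estimate, which turns out to be summable. Both of the following lemmas are proved in Appendix~\ref{app}.

\begin{lemma}[nonlinear estimator concentration]\label{lem:conc:nl}
For every $\varepsilon>0$, there exists $C_\varepsilon\ge1$ such that, for all $\TT_H\in\T$, $\TT_h\in\T(\TT_H)\setminus\{\TT_H\}$, $n'\in\N$, and $g\in\Sigma_{n'}$, there is a set $\UU\subseteq\TT_H$ with
\[
\#\UU\le C_\varepsilon(\#\TT_h-\#\TT_H+n')\quad\text{and}\quad\eta_H(\TT_H\setminus\UU,u_H^\star)\le\varepsilon\,\eta_H^\star+C_\varepsilon\big(\eta_h^\star+\|\nabla u^\star-g\|\big).
\]
\end{lemma}

\begin{lemma}[summability of sparse approximation]\label{lem:sum}
Let $d\ge2$. The nonincreasing function $D(t)\coloneqq\min\{n\in\N_0:\|\nabla u^\star-g\|\le t\text{ for some }g\in\Sigma_{n+\#\TT_0}\}$ satisfies
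\[
\sum_{i=0}^\infty D(2^it)\lesssim N(t)\quad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:nonlinear}}]
In the proof of Lemma~\ref{lem:marked}, require also $C_\varepsilon(C_{\rm mon}+1)\kappa\le\varepsilon$. Since $\eta_h^\star\le\varepsilon\eta_H^\star<\eta_H^\star$, we have $\#\TT_h-\#\TT_H\ge1$. We replace Proposition~\ref{prop:conc} by Lemma~\ref{lem:conc:nl} with $n'=D(\kappa\eta_H^\star)+\#\TT_0$ and $\|\nabla u^\star-g\|\le\kappa\eta_H^\star$. Instead of~\eqref{eq:marked}, this yields
\[
\#\MM_H\lesssim N(\kappa\eta_H^\star)-N(\eta_H^\star/\kappa)+D(\kappa\eta_H^\star).
\]
Estimate~\eqref{eq:marked} was used twice. In Theorem~\ref{thm:anylambda}, the new term is harmless because $D\lesssim N$. In Lemma~\ref{lem:criterion}, it contributes
\[
\sum_{\ell=0}^LD(\kappa\eta_\ell^\star)\le\sum_{n=0}^LD(q^{-n}\kappa\eta_L^\star/C_1)\lesssim\sum_{i=0}^\infty D(2^i\kappa\eta_L^\star/C_1)\lesssim N(\kappa\eta_L^\star/C_1),
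\]
which is the bound already obtained there. All other arguments are unchanged.
\end{proof}

\section{Sharpness of the parameter conditions}\label{sec:counter}

Consider $-(u^\star)''=f$ on $\Omega=(0,1)$ with $\TT_0=\{[0,1]\}$ and $p=2$. Let $\varphi_T\ge0$ be the quadratic bubble on $T$ with $\enorm{\varphi_T}=1$, so that $|T|^2\|\varphi_T''\|_{L^2(T)}^2=12$. The solver
\begin{equation}\label{eq:bad}
\Psi_H(v_H)\coloneqq u_H^\star+\tfrac12\enorm{u_H^\star-v_H}\,w_H,\quad\text{where}\quad w_H\coloneqq(\#\TT_H)^{-1/2}\sum_{T\in\TT_H}\varphi_T,
\end{equation}
satisfies~\eqref{eq:contr} with equality and $\qalg=1/2$.

\begin{theorem}[failure of optimality]\label{thm:counter}
There exists an absolute constant $C_\sharp>0$ such that Algorithm~\ref{alg:single} with the solver~\eqref{eq:bad} has the following properties for all $0<\theta\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f=0$, $u_0^0\ne0$, and $\lambda\ge1$, the supremum in~\eqref{eq:opt} is infinite for all $s\ge C_\sharp/\theta$.
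\item If $f=\one_{(1/3,1)}$ and $\min\{1,\lambda^2\}\ge C_\sharp(1-\theta)$, it is infinite already for $s=p/d=2$.
\end{enumerate}
In both cases, $\|u^\star\|_{\mathbb A_s}<\infty$ for all $s>0$. Thus, whenever $\lambda^2\ge C_\sharp(1-\theta)$, optimal complexity and hence instance optimality fail for one of the two examples.
\end{theorem}

\begin{proof}
\textbf{Step~1 (proof of (i)).} Here, $u_H^\star=0$ and $\eta_H^\star=0$ for all meshes. Since
\[
\enorm{u_\ell^1-u_\ell^0}\le3\,\enorm{u_\ell^1}\le\sqrt{12}\,\enorm{u_\ell^1}\le\eta_\ell(u_\ell^1),
\]
we have $\kk[\ell]=1$ and $\HH_\ell^1\ge2^{-\ell-1}\enorm{u_0^0}$. Neighboring elements have comparable length, so $\eta_\ell(T,w_\ell)^2\simeq1/\#\TT_\ell$ for all $T\in\TT_\ell$. Hence, \eqref{eq:doerfler} forces $\#\MM_\ell\ge c_1\theta\,\#\TT_\ell$ with an absolute constant $c_1>0$, and $\#\TT_\ell\ge(1+c_1\theta)^\ell$. If $s\ge\max\{1,2/c_1\}/\theta$, then $(1+c_1\theta)^s\ge3$ and $(\#\TT_\ell)^s\,\HH_\ell^1\to\infty$.

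\textbf{Step~2 (proof of (ii)).} All hidden constants in this step are absolute. Let the element of $\TT_H$ containing $1/3$ have length $2^{-m}$, and call the other elements regular. The derivative $(u_H^\star)'$ is the elementwise $L^2$-projection of $(u^\star)'$ onto affine functions. Thus, $(u_H^\star)'=(u^\star)'$ on regular elements. The point $1/3$ always divides its element in the ratio $1:2$ or $2:1$. Since $v_H''$ is piecewise constant, scaling gives $c_0>0$ with
\[
\enorm{u^\star-u_H^\star}=c_0\,2^{-3m/2}\quad\text{and}\quad\eta_H^\star\simeq2^{-3m/2}\lesssim\eta_H(v_H)\quad\text{for all }v_H\in\XX_H.
\]
By~\eqref{eq:closure}, it follows that $N(t)\lesssim\log(2+1/t)$, so that all rates are achievable. Moreover, the solver terminates on each level, and $m\to\infty$ by~\eqref{eq:full}.

Each refinement step bisects an interval at most once. For $m\ge1$, let $\ell=\ell_m$ be the first level on which the length $2^{-m}$ is reached, and set $e\coloneqq\enorm{u_\ell^\star-u_\ell^\kk}$. If $\kk=1$, then $u_\ell^0\in\XX_{\ell-1}$ and Galerkin orthogonality yield
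\[
2e\ge\enorm{u_\ell^\star-u_{\ell-1}^\star}=\sqrt7\,c_0\,2^{-3m/2}\gtrsim\eta_\ell^\star.
\]
If $\kk\ge2$, then~\eqref{eq:stop} fails for $\kk-1$, and
\[
6e\ge\enorm{u_\ell^{\kk-1}-u_\ell^{\kk-2}}>\lambda\,\eta_\ell(u_\ell^{\kk-1})\gtrsim\lambda\,\eta_\ell^\star.
\]
In both cases, \eqref{A1} shows $e\gtrsim\min\{1,\lambda\}\,\eta_\ell(u_\ell^\kk)$. Since $u_\ell^\kk=u_\ell^\star+e\,w_\ell$, there is an absolute constant $c_2>0$ such that all regular elements satisfy
\[
\eta_\ell(T,u_\ell^\kk)^2\ge12\,e^2/\#\TT_\ell\ge c_2\min\{1,\lambda^2\}\,\eta_\ell(u_\ell^\kk)^2/\#\TT_\ell.
\]
The unmarked elements carry at most $(1-\theta)\eta_\ell(u_\ell^\kk)^2$. For $C_\sharp\ge10/c_2$, at most $\#\TT_\ell/10$ regular elements are therefore unmarked, and $\#\TT_{\ell+1}\ge1.9\,\#\TT_\ell-1$. Since $\#\TT_{\ell_m}>m$, this gives $\#\TT_{\ell_m}\gtrsim1.8^m$. We conclude with $\HH_{\ell_m}^\kk\gtrsim2^{-3m/2}$ and $1.8^2>2^{3/2}$.
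\end{proof}

\begin{remark}
The second example also shows that the logarithm in Corollary~\ref{cor:complexity} is necessary. Under~\eqref{eq:range}, we have $\HH_{\ell_m}^\kk\simeq2^{-3m/2}$ and $N(\HH_{\ell_m}^\kk)\lesssim m$, whereas $\mathtt{cost}(\ell_m,\kk)\ge\sum_{i=1}^m\#\TT_{\ell_i}\ge m^2/2$.
\end{remark}

\begin{remark}
The solver~\eqref{eq:bad} is designed to be unfavorable. It marks the limits of any theory which, like~\cite{GHPS,BFMPS}, assumes only~\eqref{eq:contr}. We do not determine the best constant in~\eqref{eq:range}, nor whether a specific solver such as multigrid admits a larger range of $\lambda$.
\end{remark}

\appendix
\section{Proofs of Proposition~\ref{prop:conc}, Lemma~\ref{lem:conc:nl}, and Lemma~\ref{lem:sum}}\label{app}

The following arguments adapt three known tools: compressible operators from adaptive wavelet methods~\cite{CDD}, multilevel decompositions on bisection meshes~\cite{CNX,FMP}, and approximation on differences of nested cells~\cite{CDPX}.

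Let $\Pi_j$ be the orthogonal projection of $L^2(\Omega)^d$ onto the fields that belong to $\mathcal P$ on each element of $\widehat\TT_j$. Set $\Delta_0\coloneqq\Pi_0$ and $\Delta_j\coloneqq\Pi_j-\Pi_{j-1}$, so that $\|g\|^2=\sum_j\|\Delta_jg\|^2$. For $\sigma\in\widehat\TT_j$, define $\Delta_\sigma g\coloneqq\one_\sigma\Delta_{j+1}g$ and
\[
\omega_\sigma\coloneqq\{x\in\Omega:\dist(x,\sigma)\le C_\omega h_j\},\qquad
\beta_\sigma(g)\coloneqq\min_{\xi\in\R^d}\|\Pi_{j+j_0}g-\xi\|_{L^2(\omega_\sigma)}.
\]
The constant $C_\omega$ depends only on $\TT_0$ and is taken large enough for the inclusions used below. The sets $\omega_\sigma$ of one generation have bounded overlap, and each $\beta_\sigma$ is a seminorm.

\begin{lemma}[oscillations of sparse fields]\label{lem:beta}
All $g\in L^2(\Omega)^d$ satisfy $\sum_{\sigma\in\F}\beta_\sigma(g)^2\lesssim\|g\|^2$. Moreover, for $\varepsilon>0$, $n\in\N$, and $g\in\Sigma_n$, there is a set $\Lambda\subset\F$ with
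\[
\#\Lambda\le C_\varepsilon n\quad\text{and}\quad\sum_{\sigma\in\F\setminus\Lambda}\beta_\sigma(g)^2\le\varepsilon^2\|g\|^2.
\]
\end{lemma}

\begin{proof}
\textbf{Step~1 (decay across generations).} We claim that
\begin{equation}\label{eq:decay}
\sum_{\sigma\in\widehat\TT_j}\beta_\sigma(\Delta_kg)^2\lesssim\frac{h_j}{h_k}\,\|\Delta_kg\|^2\quad\text{for }0\le k\le j+j_0.
\end{equation}
For $k\ge j$, take $\xi=0$. Let $k<j$. By an inverse estimate, those $\sigma$ for which $\omega_\sigma$ lies in a single element of $\widehat\TT_k$ contribute at most $C(h_j/h_k)^2\|\Delta_kg\|^2$. All other $\omega_\sigma$ lie within distance $Ch_j$ of the element boundaries of $\widehat\TT_k$. This strip covers a fraction $\lesssim h_j/h_k$ of each element, so $\xi=0$ and the $L^\infty$--$L^2$ inverse estimate prove~\eqref{eq:decay}. Since $\Pi_{j+j_0}=\sum_{k\le j+j_0}\Delta_k$, Young's inequality for convolutions yields the first assertion.

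\textbf{Step~2 (truncation of long chains).} Let $g=\sum_{i=1}^n\one_{\sigma_i}P_i$. Let $\mathcal S$ consist of the $\sigma_i$ and of all simplices both of whose children contain some $\sigma_i$. Then, $\#\mathcal S\le2n$. For $m\in\N$, let $\Lambda_0$ consist of $\mathcal S$ and all ancestors at most $m$ generations above a member of $\mathcal S$, so that $\#\Lambda_0\le2(m+1)n$.

Let $\sigma\notin\Lambda_0$ with $\Delta_\sigma g\ne0$. Then, $\sigma$ strictly contains some $\sigma_i$. Descending through the unique children with this or the property of being some $\sigma_i$, we reach a first $\sigma'\in\mathcal S$ after $r>m$ generations. On $\sigma\setminus\sigma'$, the field $g$ equals a single $P\in\mathcal P$. Let $Q$ be the $L^2(\sigma')$-projection of $g-P$ onto $\mathcal P$, and let $\pi\subseteq\sigma$ be the parent of $\sigma'$. Then, $\Delta_\sigma g=\Delta_\sigma(\one_{\sigma'}Q)$ and $\Delta_\pi g=\Delta_\pi(\one_{\sigma'}Q)$. Consequently,
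\[
\|\Delta_\sigma g\|^2\lesssim2^{-r}\|\one_{\sigma'}Q\|^2\lesssim2^{-r}\|\Delta_\pi g\|^2.
\]
The first estimate follows from $|\sigma'|=2^{-r}|\sigma|$ and the $L^\infty$--$L^2$ inverse estimate on the children of $\sigma$. The second is an equivalence of norms on $\mathcal P$, since $\one_{\sigma'}Q$ is a polynomial on $\pi$ only for $Q=0$ and all pairs $(\pi,\sigma')$ are affinely equivalent. As $\sigma$ is determined by $\sigma'$ and $r$, summation shows that
\[
\widetilde g\coloneqq\Pi_0g+\sum_{\tau\in\Lambda_0}\Delta_\tau g\quad\text{satisfies}\quad\|g-\widetilde g\|^2\lesssim2^{-m}\|g\|^2\quad\text{and}\quad\|\widetilde g\|\le\|g\|.
\]

\textbf{Step~3 (choice of $\Lambda$).} Let $\Lambda$ consist of all $\sigma$ with $\gen\sigma\le m$ and all $\sigma$ for which $\omega_\sigma$ meets some $\tau\in\Lambda_0$ with $-j_0\le\gen\sigma-\gen\tau\le m$. Then, $\#\Lambda\lesssim2^m(m+1)n$. For $\sigma\in\widehat\TT_j\setminus\Lambda$, we have $\Pi_{j+j_0}\widetilde g=\sum_{k\le j-m}\Delta_k\widetilde g$ on $\omega_\sigma$. Hence, \eqref{eq:decay} and Young's inequality give $\sum_{\sigma\notin\Lambda}\beta_\sigma(\widetilde g)^2\lesssim2^{-m/d}\|g\|^2$. We apply the first assertion to $g-\widetilde g$ and choose $m$ large.
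\end{proof}

We call a bounded linear operator $\KK$ on $L^2(\Omega)^d$ \emph{compressible} if, for every $\varepsilon>0$, there exists $C_\varepsilon\in\N$ with
\[
\dist(\KK g,\Sigma_{C_\varepsilon n})\le\varepsilon\|g\|\quad\text{for all }n\in\N\text{ and }g\in\Sigma_n.
\]
If $\KK$ depends on $\TT_H$, its norm and $C_\varepsilon$ must be bounded independently of $\TT_H$. Since $\Sigma_n+\Sigma_m\subseteq\Sigma_{n+m}$, linear combinations and products of compressible operators are compressible. So are limits in the operator norm, if the convergence is uniform in $\TT_H$.

We also need a Cl\'ement-type operator $J_H\colon H^1_0(\Omega)\to\XX_H$. For each interior Lagrange node $z$, choose an element $T_z\ni z$, and let $(J_Hv)(z)$ be the value at $z$ of the $L^2(T_z)$-projection of $v$ onto polynomials of degree $p$. This operator is locally $L^2$-stable and satisfies $\|\nabla J_Hv\|\lesssim\|\nabla v\|$. Moreover, $J_Hv=v$ on $T$ if $v$ is continuous and a polynomial of degree at most $p$ on each element touching $T$. If $v$ is extended by zero, then
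\begin{equation}\label{eq:clement}
\|v-J_Hv\|_{L^2(T)}\lesssim\min_{P\text{ affine}}\|v-P\|_{L^2(B_T)}
\end{equation}
for a sufficiently large ball $B_T$ centered in $T$ with radius $\simeq\diam T$. Indeed, affine functions are reproduced on $T$ unless $T$ touches $\partial\Omega$. In that case, $|B_T\setminus\Omega|\gtrsim|B_T|$ and hence $\|P\|_{L^2(B_T)}\lesssim\|P\|_{L^2(B_T\setminus\Omega)}\le\|v-P\|_{L^2(B_T)}$, so that local stability suffices.

\begin{lemma}[compressibility of the Ritz projection]\label{lem:ritz}
The orthogonal projection $P_H$ of $L^2(\Omega)^d$ onto $\nabla\XX_H$ is compressible.
\end{lemma}

\begin{proof}
For $\sigma\in\widehat\TT_j$, let $V_\sigma$ consist of all functions in $\XX_H$ that are $\widehat\TT_j$-piecewise polynomials and vanish outside $\omega_\sigma$. Only finitely many $V_\sigma$ are nontrivial, and $\nabla V_\sigma\subseteq\Sigma_C$ for a fixed $C$. Let $P_\sigma$ be the orthogonal projection onto $\nabla V_\sigma$, and set $S\coloneqq\sum_{\sigma\in\F}P_\sigma$.

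\textbf{Step~1 (compressibility of $S$).} For $v\in V_\sigma$ and $\xi\in\R^d$, we have $\langle g,\nabla v\rangle=\langle\Pi_{j+j_0}g-\xi,\nabla v\rangle$. Thus, $\|P_\sigma g\|\le\beta_\sigma(g)$, and Lemma~\ref{lem:beta} gives $0\le S\le C_SI$ with a uniform constant $C_S$. The same bounds hold for $S'\coloneqq\sum_{\sigma\notin\Lambda}P_\sigma$ and any $\Lambda\subset\F$. Hence,
\[
\|S'g\|^2\le C_S\langle S'g,g\rangle\le C_S\sum_{\sigma\notin\Lambda}\beta_\sigma(g)^2.
\]
Since $(S-S')g\in\Sigma_{C\#\Lambda}$, Lemma~\ref{lem:beta} shows that $S$ is compressible.

\textbf{Step~2 (stable decomposition).} Let $v\in\XX_H$. In this step, $j$ runs through $d\N_0$. Let $J_j$ be the Cl\'ement-type operator of $\mathcal S_j\coloneqq\TT_H\wedge\widehat\TT_j\in\T$, so that $J_jv=v$ for large $j$. The elements of $\mathcal S_j$ of generation less than $j$ belong to $\TT_H$. Hence, $v-J_jv$ vanishes on those of generation less than $j-j_0$. The remaining elements have diameter $\simeq h_j$, and their balls $B_T$ have bounded overlap. Let $v_j$ be obtained by restricting the Fourier transform of the zero extension of $v$ to $|\xi|\le1/h_j$. Then, \eqref{eq:clement}, the Bramble--Hilbert lemma, Plancherel's theorem, and the geometric series give
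\[
\sum_jh_j^{-2}\|v-J_jv\|^2\lesssim\sum_j\big[h_j^{-2}\|v-v_j\|_{L^2(\R^d)}^2+h_j^2\|\nabla^2v_j\|_{L^2(\R^d)}^2\big]\lesssim\|\nabla v\|^2.
\]
Expand $w_0\coloneqq J_0v$ and $w_j\coloneqq J_jv-J_{j-d}v$ in the Lagrange bases of the respective meshes $\mathcal S_j$. Since $w_j$ vanishes on the elements of generation less than $j-d-j_0$, each nonzero term has a support of diameter $\simeq h_j$. It thus lies in $V_\sigma$, where $\sigma\in\widehat\TT_j$ contains its node, and each $\sigma$ receives a bounded number of terms. Inverse estimates and the Friedrichs inequality yield $v=\sum_\sigma v_\sigma$ with $v_\sigma\in V_\sigma$ and
\[
\sum_\sigma\|\nabla v_\sigma\|^2\lesssim\sum_jh_j^{-2}\|w_j\|^2\lesssim\|\nabla v\|^2.
\]

\textbf{Step~3 (polynomial approximation of $P_H$).} For $g=\nabla v\in\nabla\XX_H$, Step~2 shows $\|g\|^2=\sum_\sigma\langle P_\sigma g,\nabla v_\sigma\rangle\lesssim\langle Sg,g\rangle^{1/2}\|g\|$. Thus, the self-adjoint operator $S$ is uniformly positive definite on $\nabla\XX_H$ and vanishes on its orthogonal complement. Therefore, the compressible operators $I-(I-S/C_S)^m$ converge to $P_H$ in norm, uniformly in $\TT_H$.
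\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:conc}}]
We may assume $n\coloneqq\#\TT_h-\#\TT_H\ge1$ and $\varepsilon\le1$. The proof has three steps.

\textbf{Step~1 (compressibility of the differential operator).} Define $\KK\colon L^2(\Omega)^d\to\nabla H^1_0(\Omega)$ by $\langle\KK\nabla v,\nabla w\rangle=\langle\bb\cdot\nabla v+cv,w\rangle$ for $v,w\in H^1_0(\Omega)$, and by zero on the orthogonal complement of $\nabla H^1_0(\Omega)$. By the Rellich theorem, $\KK$ is compact. It is thus the norm limit of the operators $\Pi_j\KK$, whose range lies in $\Sigma_{\#\widehat\TT_j}$. Multiplication by $\bA$ is the norm limit of multiplications by $\widehat\TT_j$-piecewise constant matrices, which map $\Sigma_m$ into $\Sigma_{m+\#\widehat\TT_j}$. Hence, $\bA$ and $\BB\coloneqq\bA+\KK$ are compressible, and $b(v,w)=\langle\BB\nabla v,\nabla w\rangle$.

\textbf{Step~2 (sparse approximation of the flux difference).} Let $e\coloneqq u_h^\star-u_H^\star$, so that $\|\nabla e\|\lesssim\eta_H^\star$ by~\eqref{A3} and~\eqref{QM}. Let $\mathcal R$ be the set of elements of $\TT_H$ that touch an element of $\TT_H\setminus\TT_h$. Then, $\#\mathcal R\lesssim n$, and $e-J_He$ vanishes outside $\bigcup\mathcal R$. Since $\#(\TT_h\setminus\TT_H)\le2n$, we obtain
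\begin{equation}\label{eq:y0}
y_0\coloneqq\nabla(e-J_He)\in\Sigma_{Cn},\qquad\nabla e-y_0\in\nabla\XX_H,\qquad\|y_0\|\lesssim\|\nabla e\|.
\end{equation}
By ellipticity, $E\coloneqq I-\nu P_H\BB$ is a contraction on $\nabla\XX_H$ for small $\nu>0$, with a factor $q_E<1$ independent of $\TT_H$. Galerkin orthogonality means $E\nabla e=\nabla e$. Therefore, $\|\nabla e-E^my_0\|\lesssim q_E^m\|\nabla e\|$. For each $m$, the operator $\bA E^m$ is compressible by Step~1 and Lemma~\ref{lem:ritz}. Hence, $G\coloneqq\bA\nabla e$ satisfies $\dist(G,\Sigma_{C_\varepsilon n})\le\varepsilon\|\nabla e\|$. Both parts of Lemma~\ref{lem:beta} now provide $\Lambda\subset\F$ with
\begin{equation}\label{eq:flux}
\#\Lambda\le C_\varepsilon n\quad\text{and}\quad\Big(\sum_{\sigma\notin\Lambda}\beta_\sigma(G)^2\Big)^{1/2}\lesssim\varepsilon\|\nabla e\|.
\end{equation}

\textbf{Step~3 (local comparison of the indicators).} Let $T\in\TT_H\setminus\mathcal R$ and $j\coloneqq\gen T$. The elements touching $T$ belong to $\TT_H\cap\TT_h$, have generation at most $j+j_0$, and form a patch $\Omega_T\subseteq\overline{\omega_T}$. Let $\overline G\coloneqq\overline{\bA}\nabla e$, where $\overline{\bA}$ is the elementwise mean of $\bA$. On $\Omega_T$, we have $\Pi_{j+j_0}\overline G=\overline G$ and $|\bA-\overline{\bA}|\lesssim h_j$. Inverse estimates show
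\begin{align*}
&h_j\|\Div G\|_{L^2(T)}+h_j^{1/2}\|[\![G\cdot\boldsymbol n]\!]\|_{L^2(\partial T\cap\Omega)}\\
&\qquad\lesssim\min_{\xi\in\R^d}\|\overline G-\xi\|_{L^2(\Omega_T)}+h_j\|\nabla e\|_{L^2(\Omega_T)}\lesssim\beta_T(G)+h_j\|\nabla e\|_{L^2(\Omega_T)}.
\end{align*}
Including the lower-order terms, we arrive at
\begin{equation}\label{eq:local}
\eta_H(T,u_H^\star)\le\eta_h(T,u_h^\star)+C\big[\beta_T(G)+h_j\|e\|_{H^1(\Omega_T)}\big].
\end{equation}
Let $\UU$ consist of $\mathcal R$, of $\TT_H\cap\Lambda$, and of the $\mathcal O(\varepsilon^{-d})$ elements with $h_{\gen T}>\varepsilon$. Then, $\#\UU\le C_\varepsilon n$, and~\eqref{eq:flux}--\eqref{eq:local} give $\eta_H(\TT_H\setminus\UU,u_H^\star)\le\eta_h^\star+C\varepsilon\,\eta_H^\star$. Rescaling $\varepsilon$ concludes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:conc:nl}}]
For $p=1$, the nonlinearity maps each $\Sigma_m$ into itself. Indeed, for distinct $\sigma_i\in\F$ and $\xi_i\in\R^d$, the identity $\bA(0)=0$ and a telescoping sum show
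\[
\bA\Big(\sum_i\one_{\sigma_i}\xi_i\Big)=\sum_i\one_{\sigma_i}\Big[\bA\Big(\sum_{\sigma_k\supseteq\sigma_i}\xi_k\Big)-\bA\Big(\sum_{\sigma_k\supsetneq\sigma_i}\xi_k\Big)\Big]\quad\text{almost everywhere}.
\]
Define $n$, $e$, $\mathcal R$, and $y_0$ as in the preceding proof, so that~\eqref{eq:y0} holds. Set
\[
\BB(y)\coloneqq\bA(\nabla u_h^\star)-\bA(\nabla u_h^\star-y),\qquad\BB_g(y)\coloneqq\bA(g)-\bA(g-y),\qquad r\coloneqq\|\nabla u_h^\star-g\|.
\]
Both maps are Lipschitz continuous on $L^2(\Omega)^d$ and vanish at zero. Moreover, $\|\BB(y)-\BB_g(y)\|\lesssim r$ and $\BB_g(\Sigma_m)\subseteq\Sigma_{m+2n'}$. By strong monotonicity, $y\mapsto y-\nu P_H\BB(y)$ is a uniform contraction on $\nabla e+\nabla\XX_H$ for small $\nu>0$. Its fixed point is $\nabla e$. The iterates $y_i$ starting from $y_0$ thus satisfy $\|\nabla e-y_i\|\lesssim q_E^i\|\nabla e\|$ with some $q_E<1$.

Let $0<\zeta\le1$ and $\widetilde y_0\coloneqq y_0$. Given $\widetilde y_i$, use Lemma~\ref{lem:ritz} to choose a sparse field $z_i$ with $\|z_i-P_H\BB_g(\widetilde y_i)\|\le\zeta\|\BB_g(\widetilde y_i)\|$, and set $\widetilde y_{i+1}\coloneqq\widetilde y_i-\nu z_i$. Then, $\widetilde y_i\in\Sigma_{C(i,\zeta)(n+n')}$ and
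\[
\|y_{i+1}-\widetilde y_{i+1}\|\lesssim\|y_i-\widetilde y_i\|+r+\zeta\|\nabla e\|.
\]
Hence, $\|y_i-\widetilde y_i\|\le C(i)(r+\zeta\|\nabla e\|)$. We choose first $i$ large and then $\zeta$ small. Comparing $G\coloneqq\BB(\nabla e)=\bA(\nabla u_h^\star)-\bA(\nabla u_H^\star)$ with $\BB_g(\widetilde y_i)$, we obtain
\[
\dist(G,\Sigma_{C_\varepsilon(n+n')})\le\varepsilon\|\nabla e\|+C_\varepsilon r.
\]
Lemma~\ref{lem:beta} provides $\Lambda$ with $\#\Lambda\le C_\varepsilon(n+n')$ and $(\sum_{\sigma\notin\Lambda}\beta_\sigma(G)^2)^{1/2}\lesssim\varepsilon\|\nabla e\|+C_\varepsilon r$. Since $G$ is piecewise constant, \eqref{eq:local} holds without its last term. We conclude with $\UU\coloneqq\mathcal R\cup(\TT_H\cap\Lambda)$, the bounds $\|\nabla e\|\lesssim\eta_H^\star$ and $r\lesssim\eta_h^\star+\|\nabla u^\star-g\|$, and a rescaling of $\varepsilon$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:sum}}]
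Let $\TT_H\in\T$ and $g\coloneqq\nabla u_H^\star$. The elements of $\TT_H$ and their ancestors are called nodes. The height of a node $\sigma$ is the maximum of $\gen T-\gen\sigma$ over all $T\in\TT_H$ with $T\subseteq\sigma$. Let $n_i$ be the number of nodes of height $i$, so that $\sum_{i\ge1}n_i=\#\TT_H-\#\TT_0$. We show that there is a constant $C_0$ such that, for each $i\ge1$,
\begin{equation}\label{eq:prune}
\|\nabla u^\star-g_i\|\le C_0\,2^i\,\eta_H^\star\quad\text{for some }g_i\in\Sigma_{Cn_i+\#\TT_0}.
\end{equation}
This implies the lemma: If $\TT_H$ realizes $N(t/(2C_0))$, then $D(2^{i-1}t)\lesssim n_i$, and we sum over $i$ and use~\eqref{eq:doubling}. The proof of~\eqref{eq:prune} has three steps.

\textbf{Step~1 (paths of elements).} Let $T,T'\in\TT_H$ share a face inside an element of $\TT_0$. Across this face, $\bff$ is continuous and the jump of $g$ is parallel to $\boldsymbol n$. Strong monotonicity thus gives $|[\![g]\!]|\lesssim|[\![\bA(g)\cdot\boldsymbol n]\!]|$ and hence $|T|\,\big|g|_T-g|_{T'}\big|^2\lesssim\eta_H(T,u_H^\star)^2$. For a union $W$ of elements, write $\eta(W)^2\coloneqq\sum_{T\subseteq W}\eta_H(T,u_H^\star)^2$. Suppose that $W$ lies in one element of $\TT_0$ and consists of $\mathcal O(2^i)$ elements of volume $\gtrsim2^{-i}|W|$. If $T$ and $T'$ are joined by a path of face neighbors in $W$, the Cauchy--Schwarz inequality yields
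\begin{equation}\label{eq:path}
|W|\,\big|g|_T-g|_{T'}\big|^2\lesssim4^i\,\eta(W)^2.
\end{equation}

\textbf{Step~2 (pruning).} Call a node tall if its height is at least $i$, and short otherwise. The maximal short nodes $\tau$ partition $\Omega$. Let $\xi_\tau$ be the value of $g$ on some element in $\tau$. Then, \eqref{eq:path} shows $\|g-\xi_\tau\|_{L^2(\tau)}\lesssim2^i\eta(\tau)$, and therefore $\|g-\sum_\tau\one_\tau\xi_\tau\|\lesssim2^i\eta_H^\star$.

The tall nodes form a forest with $n_i$ leaves. Hence, at most $n_i$ of them have two tall children, and those with exactly one tall child form at most $2n_i$ maximal chains. Each maximal short node belongs to $\TT_0$, is a child of one of the $n_i$ leaves, or is the short child of a node in a chain. It remains to reduce the terms of the last kind to a bounded number per chain.

\textbf{Step~3 (compression of a chain).} Let $\sigma_0\supset\dots\supset\sigma_{r-1}$ be a maximal chain, where $\sigma_{k-1}$ has the tall child $\sigma_k$ and the short child $\tau_k$. The simplices $\tau_k$ and $\tau_{k+1}$ contain open balls of a common radius $\varrho\simeq\diam\sigma_{k-1}$. Fix $m\in\N$, depending only on $\TT_0$, such that $\diam\sigma_{k+m}<\varrho$ whenever $k+m\le r$. If $r\le m$, nothing needs to be done. Otherwise, let $k\le r-m$.

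Since $d\ge2$, we can shift the segment between the centers of the two balls by less than $\varrho$ in an orthogonal direction such that it misses $\sigma_{k+m}$. After a small perturbation, it also misses all $(d-2)$-dimensional subsimplices of $\TT_H$. By convexity of $\sigma_{k-1}$, it defines a path of face neighbors from $\tau_k$ to $\tau_{k+1}$ in $W_k\coloneqq\tau_k\cup\dots\cup\tau_{k+m}$. Thus, \eqref{eq:path} gives $|\tau_k|^{1/2}|\xi_{\tau_{k+1}}-\xi_{\tau_k}|\lesssim2^i\eta(W_k)$. With $|\tau_{k+1}|=|\tau_k|/2$, it follows that
\[
|\tau_k|^{1/2}\,|\xi_{\tau_k}-\xi_{\tau_1}|\lesssim2^i\sum_{k'<k}2^{-(k-k')/2}\,\eta(W_{k'}).
\]
Young's inequality and the bounded overlap of the $W_k$ yield
\[
\sum_{k=1}^{r-m}|\tau_k|\,|\xi_{\tau_k}-\xi_{\tau_1}|^2\lesssim4^i\sum_{k=1}^r\eta(\tau_k)^2.
\]
We replace $\sum_{k=1}^{r-m}\one_{\tau_k}\xi_{\tau_k}$ by $(\one_{\sigma_0}-\one_{\sigma_{r-m}})\xi_{\tau_1}$, which leaves $m+2$ terms for this chain. The short children of different chains do not overlap, so all replacements together cause an error $\lesssim2^i\eta_H^\star$. With~\eqref{A3}, the resulting field $g_i$ satisfies~\eqref{eq:prune}.
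\end{proof}

\end{document}
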